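\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true,colorlinks,citecolor=magenta,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assump}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Immersed Weingarten hypersurfaces]{Immersed Weingarten hypersurfaces in space forms and Yau's problem on constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed hypersurfaces immersed in hyperbolic space, Euclidean space or an open hemisphere on which a function of the principal curvatures is constant, with no assumption of convexity or embeddedness. In the first part we show that a closed connected immersed hypersurface with constant $k$-th mean curvature, $2\le k\le n$, is a geodesic sphere. The case $k=2$ answers Yau's question on hypersurfaces of constant scalar curvature. The proof rests on a filling theorem: if the sum of any $n-1$ principal curvatures is positive, then the hypersurface bounds an immersed compact domain.

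In the second part we determine, for $n\ge3$, which concave elliptic curvature functions of degree one have this rigidity property. It holds if and only if the cone of definition does not contain $(1,0,\dots,0)$. For every other such function we construct non-round immersed spheres on which it is constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X:M^n\to N^{n+1}$, $n\ge2$, be a smooth immersion of a closed connected manifold, where $N$ is the hyperbolic space $\HH^{n+1}$, the Euclidean space $\RR^{n+1}$ or an open hemisphere. Let $\kappa=(\kappa_1,\dots,\kappa_n)$ be the principal curvatures with respect to a unit normal $\nu$. We consider the Weingarten equation
\begin{equation}\label{W}
 f(\kappa)=c,
\end{equation}
where $f$ is symmetric and increasing and $c$ is a constant. Its solutions are the stationary points of the constrained curvature flows
\[
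 \frac{\partial X}{\partial t}=\bigl(\phi(t)-f(\kappa)^\alpha\bigr)\nu,\qquad \alpha>0 .
\]

Andrews, Chen and Wei \cite{ACW} proved convergence of such flows in $\HH^{n+1}$ for initial hypersurfaces which have positive sectional curvature or are strictly h-convex, that is, $\kappa_i>1$. They drew two kinds of consequences: Alexandrov--Fenchel type inequalities, and a rigidity theorem for strictly h-convex hypersurfaces on which a function of the shifted curvatures $\lambda_i=\kappa_i-1$ is constant \cite[Corollary 1.8]{AC W}. One of their aims was to weaken the convexity needed in this theory. The quermassintegral inequalities have recently been extended to all convex bodies by Wei and Zhang \cite{WZ}. Here we ask what is needed for rigidity.

For embedded hypersurfaces, the method of Alexandrov \cite{Al} shows that solutions of an elliptic equation \eqref{W} are spheres. For the higher order mean curvatures this was proved by Ros \cite{R1,R2}, Korevaar \cite{Ko} and Montiel and Ros \cite{MR}, and for their shifted versions by Hu, Wei and Zhou \cite{HWZ}. Embeddedness cannot be dropped when $f$ is the mean curvature, by the examples of Hsiang, Teng and Yu \cite{Hs,HTY} and of Wente \cite{We}. Yau \cite[Problem 31]{Y} asked whether a closed hypersurface of Euclidean space with constant scalar curvature must be a sphere. For immersions this is known under further hypotheses, such as star-shapedness \cite{Hsiung}, nonnegative sectional curvature \cite{CY} or curvature pinching \cite{Li}. We know of no earlier proof in general.

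The paper has three main results.
\begin{itemize}
\item[(1)] For the $k$-th mean curvature with $k\ge2$, and in particular for the scalar curvature, no further hypothesis is needed.
\item[(2)] For $n\ge3$, one algebraic condition decides whether a concave curvature function has this property.
\item[(3)] A closed immersed hypersurface bounds an immersed domain whenever the sum of any $n-1$ principal curvatures is positive.
\end{itemize}
Precise statements follow.

\subsection{Constant higher order mean curvature}
Write $E_k=\binom nk^{-1}\sigma_k$ for the normalized elementary symmetric functions, with $E_0=1$. Fix an origin in $N$, the centre in the case of a hemisphere. In this subsection $\nu$ is chosen to point outward at some point of $M$ farthest from the origin. Geodesic spheres in $N$ have positive curvatures for the outward normal.

\begin{thm}\label{thm1}
Let $X:M^n\to N^{n+1}$ be a smooth immersion of a closed connected manifold, and let $2\le k\le n$. If $E_k(\kappa)$ is constant, then $X$ is an embedding onto a geodesic sphere. In particular, this holds if the induced metric has constant scalar curvature.
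\end{thm}

The same proof covers quotients, and the shifted quotients which occur in the equality cases of \cite{ACW}.

\begin{thm}\label{thm2}
Let $0\le l<k\le n$ and $k\ge2$. The conclusion of Theorem \ref{thm1} holds if either
\begin{itemize}
\item[(i)] $E_l(\kappa)$ has no zeros and $E_k(\kappa)/E_l(\kappa)$ is constant, or
\item[(ii)] $N=\HH^{n+1}$, $E_l(\lambda)$ has no zeros and $E_k(\lambda)/E_l(\lambda)$ is constant, where $\lambda_i=\kappa_i-1$.
\end{itemize}
\end{thm}

Both theorems are proved in \S\ref{sec:rigid}, from a statement which requires neither concavity nor homogeneity of $f$.

\subsection{General curvature functions}
To explain the difference between $k=1$ and $k\ge2$, we use the structure conditions of Caffarelli, Nirenberg and Spruck \cite{CNS}. Let $\Gamma_+$ be the positive cone in $\RR^n$.

\begin{assump}\label{As}
$\Gamma$ is an open convex symmetric cone with $\Gamma_+\subset\Gamma\subset\{E_1>0\}$, and $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is a symmetric function such that
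\begin{itemize}
\item[(i)] $f>0$ and $\partial f/\partial\kappa_i>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$;
\item[(ii)] $f$ is concave and homogeneous of degree one, and $f(1,\dots,1)=1$.
\end{itemize}
\end{assump}

\begin{thm}\label{thm3}
Let $n\ge3$, let $(f,\Gamma)$ satisfy Assumption \ref{As}, and let $N$ be any one of the three ambient spaces. The following are equivalent:
\begin{itemize}
\item[(i)] $(1,0,\dots,0)\notin\Gamma$;
\item[(ii)] every closed connected immersed hypersurface in $N$ with $\kappa\in\Gamma$ and $f(\kappa)$ constant is a geodesic sphere.
\end{itemize}
If $(1,0,\dots,0)\in\Gamma$, then \eqref{W} is solved by a non-round immersion of $S^n$ for every $c>0$ when $N=\RR^{n+1}$, and for every sufficiently large $c$ in the other two spaces.
\end{thm}

\begin{rem}
Apply this to a multiple of $E_2^{1/2}(\kappa+\varepsilon E_1(\kappa)(1,\dots,1))$ with $\varepsilon>0$. It follows that for $n\ge3$ the equation $H^2-\theta|A|^2=1$ has non-round closed solutions in $\RR^{n+1}$ for every $\theta\in(0,1)$. By Theorem \ref{thm1} it has none for $\theta=1$. The scalar curvature is thus exactly the borderline case.
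\end{rem}

\begin{rem}
The implication (i)$\Rightarrow$(ii) also holds for $n=2$. We do not prove the converse in that dimension.
\end{rem}

The examples are constructed in \S\S\ref{sec:rot}--\ref{sec:ex}. They are doubly rotational, and the use of two monotone quantities and a count of loops is modelled on \cite{Hs,HTY}. For the mean curvature these quantities come from flux integrals. For general $f$ we obtain them from the Codazzi equation.

\subsection{Hypersurfaces which bound}
The main step towards Theorem \ref{thm1} does not involve any equation.

\begin{thm}\label{thm4}
Let $X:M^n\to N^{n+1}$, $n\ge2$, be a smooth immersion of a closed manifold with unit normal $\nu$, and suppose that
\begin{equation}\label{P}
 \sum_{j\ne i}\kappa_j>0\qquad\text{for } i=1,\dots,n .
\end{equation}
Then there are a compact manifold $\Omega^{n+1}$ with $\partial\Omega=M$ and an immersion $\Omega\to N$ extending $X$, for which $\nu$ is the outward normal.
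\end{thm}

Gromov \cite{Gr} proved this conclusion in $\RR^{n+1}$ when more than $(n+1)/2$ principal curvatures are positive, and the idea of sweeping by hyperplanes is taken from his proof. Huisken and Sinestrari \cite{HS} obtained it for two-convex hypersurfaces by mean curvature flow with surgery, which includes Theorem \ref{thm4} in $\RR^4$. Condition \eqref{P} allows $n-2$ negative principal curvatures.

Condition \eqref{P} makes every transversal hyperplane section mean convex. Two mean convex sheets cannot collide across a region which they both bound; compare \cite{LM} for the same principle along mean curvature flow. In \S\ref{sec:fill} we use it to show that a filling of any section, regular or singular, contains a collar of fixed width. The filling can then be continued across a slab of fixed height, and finitely many slabs exhaust $M$.

\begin{cor}\label{cor}
If the scalar curvature of a closed immersed hypersurface in $N$ exceeds $n(n-1)K$, where $K$ is the curvature of $N$, then the hypersurface bounds a compact parallelizable manifold.
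\end{cor}

For example, the exotic $8$-sphere immerses in $\RR^9$ but bounds no parallelizable manifold \cite{Hi,KM}. None of these immersions has positive scalar curvature.

\section{Preliminaries}

We record some facts about cones of curvatures, the ambient spaces and the maximum principle.

\subsection{Symmetric cones and quadratic forms}
The G{\aa}rding cone $\Gamma_k$ is the component of $\{E_k>0\}$ containing $\Gamma_+$. For $0\le l<k$, the function $(E_k/E_l)^{1/(k-l)}$ satisfies Assumption \ref{As} on $\Gamma_k$; see \cite{CNS,Tr}. Let $e_1,\dots,e_n$ be the standard basis of $\RR^n$. Then $e_1\notin\Gamma_k$ for $k\ge2$.

\begin{lem}\label{lem:cone}
Let $(f,\Gamma)$ satisfy Assumption \ref{As}.
\begin{itemize}
\item[(i)] If $e_1\notin\Gamma$, then every $\kappa\in\Gamma$ satisfies \eqref{P}.
\item[(ii)] If $e_1\in\Gamma$, there is $\varepsilon>0$ such that $\partial f/\partial\kappa_i\ge\varepsilon\,\partial f/\partial\kappa_j$ in $\Gamma$ for all $i,j$.
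\end{itemize}
\end{lem}
\begin{proof}
(i) Suppose that $\kappa\in\Gamma$ and that the mean $m$ of $\kappa_2,\dots,\kappa_n$ is nonpositive. By symmetry and convexity, $(\kappa_1,m,\dots,m)\in\Gamma$. Adding $(0,-m,\dots,-m)\in\overline\Gamma$ gives $\kappa_1e_1\in\Gamma$. Then $\kappa_1>0$, and so $e_1\in\Gamma$.

(ii) Concavity and homogeneity give $df_\kappa(v)\ge f(v)>0$ for $\kappa,v\in\Gamma$. Take $v=e_i-\varepsilon e_j$ with $\varepsilon$ small.
\end{proof}

The trace of the second fundamental form $h$ on the orthogonal complement of a unit vector $e$ is $\tr h-h(e,e)$. Hence \eqref{P} says that $h$ has positive trace on every $(n-1)$-dimensional tangent subspace.

\begin{lem}[Dines \cite{Di}]\label{lem:dines}
If $Q_1,Q_2$ are quadratic forms on $\RR^n$, then $\{(Q_1(v),Q_2(v)):v\in\RR^n\}$ is a convex cone. In particular it contains $(\tr Q_1,\tr Q_2)$, the traces being taken with respect to any one inner product.
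\end{lem}

\subsection{Two descriptions of the ambient space}\label{sec:models}
The Klein model, or central projection for the hemisphere, identifies $N$ with an open convex subset of $\RR^{n+1}$ whose geodesics are straight. Denote the metric of $N$ by $\bar g$, its connection by $\bar\nabla$, and the flat connection by $D$. Then $\bar\nabla_vw-D_vw$ is a linear combination of $v$ and $w$. So for any function $\tau$ we have $\bar\nabla^2\tau=D^2\tau$ on $\ker d\tau$. The second fundamental form of a regular level set, for the normal along which $\tau$ decreases, is therefore
\begin{equation}\label{proj}
 h=-|d\tau|_{\bar g}^{-1}\,D^2\tau\big|_{\ker d\tau}.
\end{equation}

Given a totally geodesic hyperplane $P\subset N$, we can also regard $N$ as an open subset of
\begin{equation}\label{static}
 \bigl(P\times\RR,\ g_P+V^2dt^2\bigr),\qquad P=\{t=0\},
\end{equation}
where $V>0$ is a function on $P$. In $\RR^{n+1}$ and $\HH^{n+1}$ the field $\partial_t$ generates translation along a geodesic normal to $P$. In the hemisphere it generates rotation about $\partial P$, and $t$ ranges over an interval of length $\pi$. The level sets of $t$ are totally geodesic, and $t\mapsto2s-t$ is the reflection in $\{t=s\}$.

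\subsection{The tangency principle}
We use the following standard form of the maximum principle.

\begin{lem}\label{lem:tan}
Let $\Gamma\subset\RR^n$ be open, convex and symmetric, and let $f\in C^\infty(\Gamma)$ be symmetric with $\partial f/\partial\kappa_i>0$. In local coordinates $(y,w)\in\RR^n\times\RR$ on a Riemannian manifold, let $w=u_1(y)$ and $w=u_2(y)$ be smooth graphs with $\kappa\in\Gamma$ and $f(\kappa)=c$ for the upward normals. Suppose that $u_1-u_2$ and its gradient vanish at $0$, and that $u_1\le u_2$ on a half-ball centred at $0$. Then $u_1=u_2$ on a smaller half-ball.
\end{lem}
\begin{proof}
At $0$, the Weingarten map of the graph of $u_\theta=(1-\theta)u_1+\theta u_2$ is a convex combination of those of the two graphs. The symmetric matrices with eigenvalues in $\Gamma$ form an open convex set, so all these graphs have $\kappa\in\Gamma$ near $0$. Integrating the derivative of $f(\kappa)$ over $\theta\in[0,1]$ shows that $u_2-u_1$ solves a linear uniformly elliptic equation with bounded coefficients. The strong maximum principle and Hopf's lemma \cite[\S3.2]{GT} give the result. No sign condition on the zero order coefficient is needed, because the minimum is zero.
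\end{proof}

\section{Filling by an immersed domain}\label{sec:fill}

This section contains the proof of Theorem \ref{thm4}. We regard $N$ as a convex subset of $\RR^{n+1}$, as in \S\ref{sec:models}, and write $z$ for the last coordinate.

\subsection{Collars and partial fillings}
Let $\nu_0$ be the Euclidean unit normal on the same side as $\nu$, and put
\[
 \Psi(p,\tau)=X(p)-\tau\nu_0(p).
\]
Choose $r>0$ such that $\Psi$ is a local diffeomorphism from $M\times(-2r,2r)$ into $N$. We pull back $z$, $D$, $\bar g$ and the Euclidean metric by $\Psi$. Locally $\tau$ is a signed Euclidean distance, so $|D\tau|=1$. By \eqref{P}, \eqref{proj} and compactness, we may decrease $r$ so that at every point
\begin{equation}\label{trace}
 \tr_{\bar g}\bigl(D^2\tau|_W\bigr)<0\qquad\text{for every subspace } W\subset\ker d\tau \text{ with } \dim W=n-1 .
\end{equation}

For a compact interval $J\subset\RR$, set
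\[
 P_J=\{z\in J\}\subset\RR^{n+1},\qquad C_J=\bigl(M\times[0,r)\bigr)\cap\Psi^{-1}(P_J).
\]
We allow $J=\{s\}$, and then write $P_s$ and $C_s$. A \emph{filling over $J$ of depth $\sigma\in(0,r]$} consists of a compact Hausdorff space $Y$, possibly empty, a continuous map $\pi:Y\to P_J$, and a homeomorphism $\iota$ from $C_J\cap\{\tau<\sigma\}$ onto an open subset of $Y$, such that
\begin{itemize}
\item[(a)] $\pi\circ\iota=\Psi$;
\item[(b)] $\pi$ is a local homeomorphism from $Y\setminus\iota(\{\tau=0\})$ to $P_J$.
\end{itemize}
This definition does not require $X$ to be transversal to any $P_s$.

A filling restricts to a filling over each subinterval. Suppose two fillings of the same depth, over adjacent intervals, have the same restriction over the common endpoint. Identifying them along this restriction gives a filling over the union. Indeed, the result is compact and Hausdorff, the maps $\iota$ fit together, and local inverses of $\pi$ over two half-balls combine to a local inverse over the ball.

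\subsection{The collar in a section}
The restriction of $\tau$ to a hyperplane $P_s$ still satisfies \eqref{trace}, because $P_s$ is affine. This has two local consequences.

\begin{lem}\label{lem:local}
Let $\tau_1,\tau_2$ be smooth functions near a point $x_0$ in $P_s\cap N$. Suppose that both satisfy \eqref{trace} at $x_0$ and take the value $\sigma$ there. Then
\begin{itemize}
\item[(i)] $x_0$ has arbitrarily small neighbourhoods which meet $\{\tau_1<\sigma\}$ in a nonempty connected set;
\item[(ii)] every neighbourhood of $x_0$ contains a point where $\tau_1<\sigma$ and $\tau_2<\sigma$.
\end{itemize}
\end{lem}
\begin{proof}
Write $\ell_i=d\tau_i(x_0)$ and $Q_i=D^2\tau_i(x_0)$. If $\ell_i=0$, then $Q_i$ has negative trace on every hyperplane of $T_{x_0}P_s$. In that case $\tr_{\bar g}Q_i<0$, and $Q_i$ has at least two negative eigenvalues.

(i) This is clear if $\ell_1\ne0$. Otherwise choose affine coordinates $(v,w)\in\RR^2\times\RR^{n-2}$ centred at $x_0$, with $Q_1$ negative definite on the $v$-plane. Choose $\delta$ small and then $\delta'$ smaller. On $\{|v|\le\delta,\ |w|\le\delta'\}$ the function $\tau_1$ is concave in $v$, and $\tau_1<\sigma$ where $|v|=\delta$. In each disc $\{w=\text{const}\}$, the set $\{\tau_1\ge\sigma\}$ is thus a compact convex subset of the interior. Its complement is connected and contains the boundary circle. The union of these circles is connected, which proves (i).

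(ii) If $\ell_1=\ell_2=0$, Lemma \ref{lem:dines} gives $v$ with $Q_1(v)<0$ and $Q_2(v)<0$. If $\ell_1=0\ne\ell_2$, there is $v$ with $Q_1(v)<0$ and $\ell_2(v)<0$, since $\{Q_1<0\}$ is open, nonempty and symmetric. The case $\ell_2=0\ne\ell_1$ is the same. If both are nonzero and $\ell_2$ is not a negative multiple of $\ell_1$, there is $v$ with $\ell_1(v)<0$ and $\ell_2(v)<0$. In all these cases the points $x_0+tv$, with $t>0$ small, have the required property.

There remains the case $\ell_2=-\mu\ell_1\ne0$ with $\mu>0$. By \eqref{trace}, $\mu Q_1+Q_2$ has negative trace on $\ker\ell_1$. Choose $v\in\ker\ell_1$ with $\mu Q_1(v)+Q_2(v)<0$, and then $w$ with
\[
 \mu^{-1}Q_2(v)<\ell_1(w)<-Q_1(v).
\]
At $x_0+tv+\frac12t^2w$ we have
\[
 \tau_i=\sigma+\tfrac12t^2\bigl(\ell_i(w)+Q_i(v)\bigr)+O(t^3),
\]
and the bracket is negative for $i=1,2$.
\end{proof}

\begin{lem}\label{lem:collar}
Let $(Y,\pi,\iota)$ be a filling over a single height $s$, of any depth. Then $\iota$ extends to all of $C_s$, giving a filling of depth $r$.
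\end{lem}
\begin{proof}
An increasing union of open embeddings is an open embedding, so $\iota$ has a maximal extension. Suppose that its depth $\sigma$ is less than $r$. The sets
\[
 A=C_s\cap\{\tau\le\sigma\},\qquad L=C_s\cap\{\tau=\sigma\}
\]
are compact. Near $L$, the map $\Psi:C_s\to P_s$ is a local diffeomorphism.

\emph{Step 1: extension across $L$.} Let $c\in L$. By Lemma \ref{lem:local}(i) there are points $c_j\to c$ with $\tau(c_j)<\sigma$. Passing to a subsequence, we have $\iota(c_j)\to d\in Y$ and $\pi(d)=\Psi(c)$. Since $\iota$ is an open embedding and $c_j$ leaves every compact subset of its domain,
\begin{equation}\label{outside}
 d\notin\iota(\{\tau<\sigma\}).
\end{equation}
In particular $\pi$ has a local inverse taking $\Psi(c)$ to $d$. Let $\iota_c$ be the composition of $\Psi$ with this inverse, on a small neighbourhood $U$ of $c$ as in Lemma \ref{lem:local}(i). The maps $\iota$ and $\iota_c$ are lifts of $\Psi$ which agree at $c_j$ for large $j$. Hence they agree on the connected set $U\cap\{\tau<\sigma\}$.

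It follows that $\iota$ extends continuously to $A$, and that near each $c\in L$ the extension is the restriction of $\iota_c$. By compactness there is $\varepsilon>0$ such that, for every $c\in L$, the lift $\iota_c$ is defined on the flat ball $B(c,3\varepsilon)\subset C_s$ and agrees there with $\iota$ on $A$. If $B(c,\varepsilon)$ meets $B(c',\varepsilon)$, then $B(c',\varepsilon)\subset B(c,3\varepsilon)$. The lifts $\iota_c$ and $\iota_{c'}$ agree at $c'$, and so on $B(c',\varepsilon)$. We have therefore extended $\iota$ to a neighbourhood of $A$, as a continuous, open and locally injective lift of $\Psi$.

\emph{Step 2: injectivity.} Suppose that $\iota(c)=\iota(c')$ for distinct $c,c'\in A$. By \eqref{outside}, both points lie in $L$. They have disjoint neighbourhoods which $\iota$ maps homeomorphically onto the same open set, and $\pi$ identifies this set with a neighbourhood of $x_0=\Psi(c)$ in $P_s$. The two restrictions of $\tau$ become functions $\tau_1,\tau_2$ near $x_0$. By Lemma \ref{lem:local}(ii), both are less than $\sigma$ at some point. This contradicts the injectivity of $\iota$ on $\{\tau<\sigma\}$.

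So $\iota$ is injective on the compact set $A$. Being continuous and locally injective, it is injective on a neighbourhood of $A$. This neighbourhood contains $C_s\cap\{\tau<\sigma'\}$ for some $\sigma'>\sigma$, contrary to maximality.
\end{proof}

\subsection{Crossing a slab}

\begin{lem}\label{lem:slab}
Every filling $(Y,\pi,\iota)$ over $s$ of depth $r$ extends to a filling over $J=[s,s+r/4]$ of depth $r/4$.
\end{lem}
\begin{proof}
For $c\in C_J$, let $c^\flat\in M\times(-2r,2r)$ be the point reached by moving vertically down from $c$ to height $s$. Since $|D\tau|=1$, this point exists, and $\rho(c):=\tau(c^\flat)$ satisfies $|\rho-\tau|\le r/4$. On $Y$, define a continuous function $\rho$ to be $\tau\circ\iota^{-1}$ on the image of $\iota$ and $r$ elsewhere.

The map $c\mapsto(\iota(c^\flat),z(c))$ is a homeomorphism
\begin{equation}\label{overlap}
 \{c\in C_J:r/4<\rho<3r/4\}\longrightarrow\{d\in Y:r/4<\rho<3r/4\}\times J .
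\end{equation}
Its inverse is given by moving vertically up, during which $\tau$ stays in $(0,r)$. Use it to identify the compact spaces
\[
 Y_1=\{c\in C_J:\rho\le r/2\},\qquad Y_2=\{d\in Y:\rho\ge r/2\}\times J
\]
along their closed subsets $\{\rho=r/2\}$. The result $Y'$ is compact and Hausdorff.

Map $Y_1$ to $P_J$ by $\Psi$, and send $(d,z)\in Y_2$ to the point at height $z$ above $\pi(d)$. These maps correspond under \eqref{overlap}, so they define a map $Y'\to P_J$. It is a local homeomorphism on $Y_2\cap\{\rho>r/2\}$ and on $Y_1\cap\{\rho<r/2,\ \tau>0\}$. It is also one near $\{\rho=r/2\}$, where \eqref{overlap} identifies $Y'$ with an open subset of $C_J\cap\{\tau>0\}$. Finally, $C_J\cap\{\tau<r/4\}$ is an open subset of $Y_1\cap\{\rho<r/2\}$, and the restriction of $Y'$ over $s$ is $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4}]
Choose $s_0$ below all values of $z\circ\Psi$, and start with the empty filling over $s_0$. Apply Lemmas \ref{lem:slab} and \ref{lem:collar} alternately, and join the slabs. After finitely many steps we have a filling $(\Omega,\pi,\iota)$ of depth $r/4$ over an interval $[s_0,s_1]$, with $s_1$ above all values of $z\circ\Psi$.

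The restriction over $s_1$ is empty, since its image is both open and compact in $P_{s_1}$. Thus $\Omega$ contains $M\times[0,r/4)$ as an open subset, and $\pi:\Omega\setminus M\to\RR^{n+1}$ is a local homeomorphism. The smooth structures induced by $\iota$ and $\pi$ agree by (a). They make $\Omega$ a compact manifold with boundary $M$, and $\pi$ an immersion extending $X$ with outward normal $\nu$. No nonconstant linear function of $\pi$ has an interior maximum. So $\pi(\Omega)$ lies in the convex hull of $X(M)$, and hence in $N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Gauss equation gives $(\sum\kappa_i)^2>\sum\kappa_i^2$. Hence there is a unit normal for which $\sum\kappa_i>0$, and then \eqref{P} holds. The manifold $\Omega$ of Theorem \ref{thm4} immerses in $\RR^{n+1}$ with codimension zero, so it is parallelizable.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec:rigid}

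\subsection{Reflection in an immersed domain}
Alexandrov \cite{Al} observed that his method applies to boundaries of immersed domains. We give the argument in full, using the midpoint function of Korevaar, Kusner and Solomon \cite{KKS}.

\begin{thm}\label{thm:gen}
Let $f$ and $\Gamma$ be as in Lemma \ref{lem:tan}. Let $X:M^n\to N^{n+1}$ be an immersion of a closed connected manifold satisfying \eqref{P}, with $\kappa\in\Gamma$ and $f(\kappa)$ constant. Then $X$ is an embedding onto a geodesic sphere.
\end{thm}
\begin{proof}
Let $\Omega$ be given by Theorem \ref{thm4}. Attach a thin outer collar to obtain an open manifold $\widetilde\Omega\supset\Omega$ with a local isometry to $N$. Fix a hyperplane $P\subset N$. Pull back to $\widetilde\Omega$ the function $t$ and the Killing field $\xi=\partial_t$ of \eqref{static}, and let $\theta$ be the flow of $\xi$. Divide $M$ into $M^+$, $M^0$ and $M^-$ according to the sign of $\langle\nu,\xi\rangle$.

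\emph{Step 1: the critical hyperplane.} For $p\in M^+$, the curve $u\mapsto\theta_{-u}(p)$ enters the interior of $\Omega$. As $t$ is bounded on $\Omega$, the curve first returns to $M$ at a finite time $\ell(p)>0$. Put $\ell=0$ on $M^0$. Then $\ell$ is lower semicontinuous on the compact set $M^+\cup M^0$, so $t-\ell/2$ attains a maximum $s$ there.

We have $M\cap\{t>s\}\subset M^+$. Indeed, $t\le s$ on $M^0$. If $q\in M^-$, follow $\xi$ from $q$ to its first return $p\in M^+\cup M^0$. Then $t(q)<t(p)-\ell(p)/2\le s$.

Define $R(p)=\theta_{2(s-t(p))}(p)$ on the open subset of $\widetilde\Omega$ where this makes sense. It is a local isometry covering the reflection in $\{t=s\}$, and $R_*\xi=-\xi$. Since $2(t-s)\le\ell$ on $M\cap\{t>s\}$, the map $R$ is defined on $M\cap\{t\ge s\}$ and sends this set into $\Omega$. Let
\[
 Z=\{p\in M:t(p)>s,\ R(p)\in M\}.
\]

\emph{Step 2: $Z$ is open and nonempty.} Let $p\in Z$. Near $p$, the image of $M$ under $R$ lies in $\Omega$, so it is tangent to $M$ at $q=R(p)$. We have $\langle R_*\nu(p),\xi\rangle<0$. Also $\langle\nu(q),\xi\rangle\le0$, because $q$ is the first return of the curve from $p$. Hence $R_*\nu(p)=\nu(q)$ and $q\in M^-$. By Lemma \ref{lem:tan}, applied to two opposite half-balls, the hypersurfaces coincide near $q$. So $Z$ is open.

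If the maximum $s$ is attained in $M^+$, the maximum point lies in $Z$. Otherwise it is attained at some $p\in M^0$ with $t(p)=s$. Choose coordinates $(y,w)$ on $P$ such that $\Omega=\{w\le u(y,t)\}$ near $p$. Then $\partial_tu=0$ at $p$, and by Step 1
\[
 u(y,2s-t)\le u(y,t)\qquad\text{for } t\le s .
\]
Lemma \ref{lem:tan} gives equality near $p$, so again $Z\ne\emptyset$.

\emph{Step 3: symmetry.} The set $Z$ is also closed in $M\cap\{t>s\}$, so it contains a component $U$ of that set. Both $U$ and $R(U)$ are open in $M$. A point $p\in\partial U$ is fixed by $R$, and is a limit of points of $U\subset M^+$ and of $R(U)\subset M^-$. So $p\in M^0$, and $M$ is a graph near $p$ as in Step 2. The half $\{t>s\}$ of a small graphical disc lies in $U$, and $R$ maps it onto the other half. Thus the compact set $\overline U\cup R(\overline U)$ is open in $M$, and equals $M$. Therefore $X(M)$ is symmetric about $\{t=s\}$.

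Let $o\in N$ be the centre of mass of $X(M)$ with respect to $n$-dimensional Hausdorff measure. In the curved cases we mean the normalized average in the standard model of $N$ in $\RR^{n+2}$. Every hyperplane of symmetry contains $o$. If we choose $P$ through $o$, it follows that $s=0$. So $X(M)$ is symmetric about every hyperplane through $o$, and is a union of spheres centred at $o$. Being connected and of dimension $n$, it is a single sphere. Finally, $X$ is a covering of this sphere, and $n\ge2$, so $X$ is an embedding.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) At the point of $M$ used to choose $\nu$, comparison with an enclosing sphere gives $\kappa\in\Gamma_+$. Hence $E_l(\kappa)$ and $E_k(\kappa)$ are positive everywhere. Since $M$ is connected, $\kappa\in\Gamma_k$ everywhere. As $k\ge2$, Lemma \ref{lem:cone}(i) gives \eqref{P}. Theorem \ref{thm:gen} applies with $f=(E_k/E_l)^{1/(k-l)}$.

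(ii) Geodesic spheres in $\HH^{n+1}$ have principal curvatures greater than $1$, so $\lambda\in\Gamma_+$ at the same point. As before, $\lambda\in\Gamma_k$ everywhere. Thus $\lambda$ satisfies \eqref{P}, and so does $\kappa$. Apply Theorem \ref{thm:gen} on the convex set $\Gamma_k+(1,\dots,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
This is Theorem \ref{thm2}(i) with $l=0$. The scalar curvature is $n(n-1)(K+E_2)$, which gives the last statement. That statement does not presuppose a global unit normal. If there were none, the theorem would apply to the connected double cover of unit normals, whose immersion is not injective.
\end{proof}

\section{Doubly rotational hypersurfaces}\label{sec:rot}

Throughout this section $n\ge3$, the pair $(f,\Gamma)$ satisfies Assumption \ref{As}, and $e_1\in\Gamma$. Fix integers $p,q\ge1$ with $p+q=n-1$. We study solutions of $f(\kappa)=1$ which are invariant under $O(p+1)\times O(q+1)$.

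\subsection{The profile equation}
Let $(x(s),y(s))$ be a unit speed curve in the open first quadrant, with $x'=-\sin\phi$ and $y'=\cos\phi$. The hypersurface $(x\omega,y\omega')\in\RR^{p+1}\times\RR^{q+1}$, where $\omega\in S^p$ and $\omega'\in S^q$, has principal curvatures
\[
 \kappa_0=\phi',\qquad a=\frac{\cos\phi}{x}\ \ (p\text{ times}),\qquad b=\frac{\sin\phi}{y}\ \ (q\text{ times}).
\]
Since $e_1\in\Gamma\subset\{E_1>0\}$, for every $(a,b)\in\RR^2$ the values of $\kappa_0$ which put this vector in $\Gamma$ form a half-line. On it $f$ increases from $0$ to $\infty$. So $f(\kappa)=1$ is equivalent to $\kappa_0=G(a,b)$ for a smooth function $G$ on $\RR^2$, and the profile equation is
\begin{equation}\label{ode}
 x'=-\sin\phi,\qquad y'=\cos\phi,\qquad \phi'=G(a,b).
\end{equation}
We have $G(1,1)=1$. By Lemma \ref{lem:cone}(ii) there is $\Lambda\ge1$ with
\begin{equation}\label{ell}
 -\Lambda\le G_a,\ G_b\le-\Lambda^{-1}.
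\end{equation}
Differentiating $xa$ and $yb$ gives the Codazzi equations
\begin{equation}\label{cod}
 xa'=(G-a)x',\qquad yb'=(G-b)y'.
\end{equation}

In the space form of curvature $K$ we again use the radii $x,y$ of the two spheres as coordinates. The profile then lies in the quadrant with metric
\[
 dx^2+dy^2+\frac{K(x\,dx+y\,dy)^2}{1-K(x^2+y^2)},
\]
and $a=\nu(x)/x$, $b=\nu(y)/y$. Away from the axes, $\kappa_0=G(a,b)$ is a regular differential equation depending smoothly on $K$. The Hessians of $x$ and $y$ are multiples of the metric, so \eqref{cod} still holds.

\subsection{Behaviour at the axes}\label{sec:axis}
Near the $y$-axis, with $\sin\phi>0$, take $x$ as the parameter. For $K=0$ we obtain
\begin{equation}\label{axis}
 x\frac{da}{dx}=G(a,b)-a,\qquad \frac{dy}{dx}=x\psi,
\end{equation}
where $b=\sqrt{1-x^2a^2}/y$ and $\psi=-a/\sqrt{1-x^2a^2}$. For small $K$ the normal is again determined by $\nu(x)=xa$. So \eqref{axis} holds with $b$ and $\psi$ smooth functions of $(x,y,a,K)$, even in $x$.

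With time $\log x$, this is a smooth autonomous system in $(x,y,a)$. It has a curve of equilibria $x=0$, $a=\alpha(y;K)$, defined by $G(a,b)=a$. The eigenvalues there are $1$, $0$ and $G_a-1<0$. The invariant manifold theorem for normally hyperbolic sets of equilibria \cite[Theorem 9.1]{Fe} gives the following, for $y$ in a compact subset of $(0,\infty)$ and $|K|$ small. Exactly one trajectory with $x>0$ issues from each equilibrium. It depends continuously on the equilibrium and on $K$. For small $x$ these trajectories fill a continuous graph
\begin{equation}\label{graph}
 a=\alpha(x,y;K),\qquad \alpha(0,y;K)=\alpha(y;K).
\end{equation}

\begin{lem}\label{lem:close}
Suppose that a solution of \eqref{axis} has $a$ bounded and $y\to y_1>0$ as $x\to0$. Then it lies on \eqref{graph} for small $x$, and the hypersurface which it generates extends smoothly across $x=0$.
\end{lem}
\begin{proof}
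We have $y=y_1+O(x^2)$. By \eqref{ell}, the function $v=a-\alpha(y_1;K)$ satisfies $x\,dv/dx=-k(x)v+O(x^2)$ with $k\ge1$. Since $v$ is bounded, integration from $x=0$ gives $v=O(x^2)$. So the solution issues from the equilibrium. Moreover $x\,da/dx\to0$, and therefore $x^{-1}dy/dx$ and $d^2y/dx^2$ have the same limit. Hence $y$ is a $C^2$ function of $x\omega\in\RR^{p+1}$. It solves a smooth elliptic equation, and so is smooth \cite[Lemma 17.16]{GT}.
\end{proof}

The same statements hold at the $x$-axis. For $u>1$, let $\gamma_u$ be the solution which starts smoothly at $(u,0)$ with $\phi=0$. It depends continuously on $(u,K)$ on compact intervals of arclength, as long as it does not meet an axis again. If it reaches the $y$-axis as in Lemma \ref{lem:close}, it generates a smooth immersion of $S^n$ with $f(\kappa)=1$. In this case we say that $\gamma_u$ \emph{closes}.

\subsection{Two monotone quantities}
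For the rest of this section $K=0$. Define $a^*,b^*>1$ by
\[
 G(a^*,0)=a^*,\qquad G(0,b^*)=b^* .
\]
Put $\beta=1-G_a(a^*,0)$ and
\[
 \Theta(a)=(a-a^*)\exp\int_{a^*}^a\Bigl(\frac{\beta}{v-G(v,0)}-\frac1{v-a^*}\Bigr)dv .
\]
The integrand is smooth, and $(a-G(a,0))\Theta'=\beta\Theta$. In particular $\Theta'>0$. By \eqref{cod} and \eqref{ell}, the function $I=x^\beta\Theta(a)$ satisfies
\begin{equation}\label{I}
 I'=x^{\beta-1}\Theta'(a)\bigl(G(a,b)-G(a,0)\bigr)x'\ \ge\ x^{\beta-1}\Theta'(a)\frac{\sin^2\phi}{\Lambda y}.
\end{equation}
Define $\tilde\beta$ and $\tilde\Theta$ in the same way from $G(0,b)$, and put $\tilde I=y^{\tilde\beta}\tilde\Theta(b)$. Since $y'=xa$,
\begin{equation}\label{J}
 \tilde I'=y^{\tilde\beta-1}\tilde\Theta'(b)\bigl(G(a,b)-G(0,b)\bigr)y'\le0 .
\end{equation}

\begin{lem}\label{lem:bounds}
Along $\gamma_u$ we have $b<b^*$. For each small $s_0>0$ there are constants $x_1,y_0>0$, locally uniform in $u$, such that $x\le x_1$ and $y\ge y_0$ for $s\ge s_0$.
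\end{lem}
\begin{proof}
The initial value $b(0)=\phi'(0)$ solves $G(1/u,b)=b$, so it lies in $(1,b^*)$. By \eqref{J}, $\tilde I<0$ for all $s>0$, and thus $b<b^*$.

By \eqref{ell}, $G(0,b)-b\ge(1+\Lambda^{-1})(b^*-b)$ for $b<b^*$. The equation for $\tilde\Theta$ then gives $|\tilde\Theta(b)|=o(|b|^{\tilde\beta})$ as $b\to-\infty$. For $s\ge s_0$,
\[
 y^{\tilde\beta}\tilde\Theta(-1/y)\le\tilde I\le\tilde I(s_0)<0,\qquad I(s_0)\le I\le x^\beta\Theta(1/x).
\]
The first expression tends to $0$ as $y\to0$, and the last tends to $-\infty$ as $x\to\infty$. This proves both bounds.
\end{proof}

In particular, $\gamma_u$ can end at a finite value of $s$ only if $x\to0$.

\subsection{Counting loops}
We say that $\gamma_u$ is \emph{trapped} once $a>a^*$, that is, $I>0$. By \eqref{I} this condition persists. It implies $\cos\phi>0$, so from then on $|\phi-2\pi m|<\pi/2$ for a fixed integer $m$. Put $Q_m=(2\pi m,2\pi m+\pi/2)$.

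\begin{lem}\label{lem:loops}
Each $\gamma_u$ is either trapped, or closes with $\phi\in Q_m$ near its end for some $m$. Let $m(u)$ be the corresponding integer. Then
\begin{itemize}
\item[(i)] the set $\{u:m(u)>j\}$ is open for every $j\ge0$, and $m(u)\to\infty$ as $u\to\infty$;
\item[(ii)] if $\gamma_{u_0}$ is trapped and $u$ is near $u_0$, then $\gamma_u$ is trapped and $m(u)=m(u_0)$;
\item[(iii)] if $\gamma_{u_0}$ closes and $u$ is near $u_0$, then either $m(u)=m(u_0)$, or $\gamma_u$ is trapped and $m(u)=m(u_0)+1$.
\end{itemize}
\end{lem}
\begin{proof}
Consider $\gamma_u$ before it is trapped, so that $a\le a^*$ and $b<b^*$. Constants below are locally uniform in $u$. If $\cos\phi\le0$ then $\phi'\ge G(0,b^*)>1$. If $\sin\phi\le0$ then $\phi'\ge G(a^*,0)>1$. So $\phi$ passes through the intervals $Q_0,Q_1,\dots$ in order, and $\phi'>1$ between them. In $Q_m$, for $s\ge s_0$,
\[
 \phi'\ge a^*-\Lambda b\ge1+\Lambda x'/y_0 .
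\]
Integration bounds the length of this part of the curve by $\pi/2+\Lambda x_1/y_0$. Hence each full turn of $\phi$ has length at most $C$.

For $m\ge1$, consider the arc on which $\phi$ runs from $2\pi m-\pi/3$ to $2\pi m-\pi/6$. There we have
\[
 \frac1{2a^*}\le x\le x_1,\qquad 0<a\le a^*,\qquad y_0\le y\le Cm,\qquad \phi'\le C .
\]
By \eqref{I}, there is $\varepsilon>0$ such that
\begin{equation}\label{gain}
 I\text{ increases by at least }\varepsilon/m\text{ on this arc}.
\end{equation}
Since $I\le0$ before trapping, a solution which is never trapped makes finitely many turns. It therefore has finite length, and $x\to0$ at its end.

This cannot happen between two intervals $Q_m$. Indeed, $x$ is nondecreasing where $\sin\phi\le0$. Where $\cos\phi<0<\sin\phi$ we have $G\ge|a|/\Lambda$, so $|\cos\phi|\,x^{1/\Lambda}$ is nondecreasing and $x$ is bounded below. Thus the solution ends in some $Q_m$, with $0<a\le a^*$. It closes by Lemma \ref{lem:close}.

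We have $m(u)>j$ exactly when $\phi$ exceeds $2\pi j+\pi/2$ at some time, and this is an open condition. For $s\le u-2\Lambda$ we have $x\ge2\Lambda$, so $\phi'\ge b^*-\Lambda/x\ge1/2$. This proves (i). Statement (ii) follows from continuous dependence.

For (iii), put $m_0=m(u_0)$ and note that $I\to0$ at the end of $\gamma_{u_0}$. So for $u$ near $u_0$, there is a time at which $\phi\in Q_{m_0}$ and $I>-\varepsilon/(m_0+1)$. If $m(u)\ne m_0$, then by \eqref{gain} the solution is trapped before $\phi$ reaches $2\pi(m_0+1)$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec:ex}

If $e_1\notin\Gamma$, statement (ii) follows from Lemma \ref{lem:cone}(i) and Theorem \ref{thm:gen}. We now assume $e_1\in\Gamma$ and construct the examples.

\subsection{Euclidean space}
Fix an integer $j>m(2)$, and define subsets of $(1,\infty)$ by
\[
 \mathcal A=\{m(u)<j\}\cup\{m(u)=j\text{ and }\gamma_u\text{ is trapped}\},\qquad \mathcal B=\{m(u)>j\}.
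\]
By Lemma \ref{lem:loops} they are open and disjoint, $2\in\mathcal A$, and $\mathcal B$ contains all large $u$. Set
\[
 u^-=\sup\mathcal A,\qquad u^+=\inf\bigl(\mathcal B\cap(u^-,\infty)\bigr).
\]
The interval $[u^-,u^+]$, which may be a point, meets neither set. So for each $u$ in it, $\gamma_u$ closes with $m(u)=j$ and generates an immersed sphere with $f(\kappa)=1$. Since $j\ge1$, the principal curvature $a$ is negative somewhere, and the sphere is not round. Scaling gives every value $c>0$.

\subsection{Hyperbolic space and the hemisphere}
We show that a closing solution persists for small $K$. For $u\in[u^-,u^+]$, the endpoints $(0,y_1)$ of $\gamma_u$ are bounded, by the length bound in Lemma \ref{lem:loops}. They satisfy $1/y_1\le b^*$. Hence $G(0,1/y_1)>0$ and $G(a^*,1/y_1)<a^*$, so $0<\alpha(y_1;0)<a^*$.

Choose a compact interval $Y$ containing a uniform neighbourhood of all these $y_1$, and a small $\delta>0$, such that
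\[
 0<\alpha(x,y;0)<a^*\qquad\text{on } [0,\delta]\times Y .
\]
Along a solution of \eqref{axis} with $x\le\delta$ and $0\le a\le a^*$, the function $y$ varies by $O(\delta^2)$. So for small $\delta$ it stays in $Y$ in what follows.

While $\phi\in Q_j$, each of the curves $\gamma_u$, $u\in[u^-,u^+]$, crosses $x=\delta$ exactly once, transversally and on the graph \eqref{graph}. For $(u,K)$ near $[u^-,u^+]\times\{0\}$ this crossing persists. There we define the continuous function
\[
 \mu(u,K)=a-\alpha(\delta,y;K).
\]
If $\mu(u,K)=0$, the solution closes.

Let $K=0$. After the crossing, the solution cannot pass through the invariant graph \eqref{graph}. If $\mu\ge0$, then $a$ stays positive until the solution closes or is trapped, so $u\notin\mathcal B$. If $\mu\le0$, then $a<a^*$ as long as $\phi\in Q_j$, so $u\notin\mathcal A$. There are points of $\mathcal A$ arbitrarily near $u^-$, and points of $\mathcal B$ arbitrarily near $u^+$. Thus $\mu(\cdot,0)$ takes both signs on an interval slightly larger than $[u^-,u^+]$.

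By continuity, $\mu(\cdot,K)$ has a zero for all sufficiently small $|K|$. The corresponding immersed sphere has $f(\kappa)=1$, and still has a negative principal curvature. Its diameter is bounded independently of $K$, so for small $K>0$ it lies in an open hemisphere. Rescaling the ambient curvature to $\pm1$ gives a non-round solution of \eqref{W} with $c=|K|^{-1/2}$. This proves Theorem \ref{thm3}.\qed

\begin{thebibliography}{99}
\bibitem{Al} A.~D. Alexandrov, \emph{A characteristic property of spheres}, Ann. Mat. Pura Appl. \textbf{58} (1962), 303--315.
\bibitem{ACW} B. Andrews, X. Chen and Y. Wei, \emph{Volume preserving flow and Alexandrov--Fenchel type inequalities in hyperbolic space}, J. Eur. Math. Soc. \textbf{23} (2021), 2467--2509; arXiv:1805.11776.
\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.
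\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Hypersurfaces with constant scalar curvature}, Math. Ann. \textbf{225} (1977), 195--204.
\bibitem{Di} L.~L. Dines, \emph{On the mapping of quadratic forms}, Bull. Amer. Math. Soc. \textbf{47} (1941), 494--498.
\bibitem{Fe} N. Fenichel, \emph{Geometric singular perturbation theory for ordinary differential equations}, J. Differential Equations \textbf{31} (1979), 53--98.
\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Gr} M. Gromov, \emph{Sign and geometric meaning of curvature}, Rend. Sem. Mat. Fis. Milano \textbf{61} (1991), 9--123.
\bibitem{Hi} M.~W. Hirsch, \emph{Immersions of manifolds}, Trans. Amer. Math. Soc. \textbf{93} (1959), 242--276.
\bibitem{Hs} W.-Y. Hsiang, \emph{Generalized rotational hypersurfaces of constant mean curvature in the Euclidean spaces, I}, J. Differential Geom. \textbf{17} (1982), 337--356.
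\bibitem{HTY} W.-Y. Hsiang, Z.-H. Teng and W.-C. Yu, \emph{New examples of constant mean curvature immersions of $(2k-1)$-spheres into Euclidean $2k$-space}, Ann. of Math. \textbf{117} (1983), 609--625.
\bibitem{Hsiung} C.-C. Hsiung, \emph{Some integral formulas for closed hypersurfaces}, Math. Scand. \textbf{2} (1954), 286--294.
\bibitem{HWZ} Y. Hu, Y. Wei and T. Zhou, \emph{A Heintze--Karcher type inequality in hyperbolic space}, J. Geom. Anal. \textbf{34} (2024).
\bibitem{HS} G. Huisken and C. Sinestrari, \emph{Mean curvature flow with surgeries of two-convex hypersurfaces}, Invent. Math. \textbf{175} (2009), 137--221.
\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres, I}, Ann. of Math. \textbf{77} (1963), 504--537.
\bibitem{Ko} N. Korevaar, \emph{Sphere theorems via Alexandrov for constant Weingarten curvature hypersurfaces}, J. Differential Geom. \textbf{27} (1988), 221--223.
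\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. \textbf{30} (1989), 465--503.
\bibitem{LM} B. Lambert and E. M\"ader-Baumdicker, \emph{A note on Alexandrov immersed mean curvature flow}, J. Geom. Anal. \textbf{34} (2024).
\bibitem{Li} H. Li, \emph{Hypersurfaces with constant scalar curvature in space forms}, Math. Ann. \textbf{305} (1996), 665--672.
\bibitem{MR} S. Montiel and A. Ros, \emph{Compact hypersurfaces: the Alexandrov theorem for higher order mean curvatures}, in: Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. \textbf{52}, 1991, 279--296.
\bibitem{R1} A. Ros, \emph{Compact hypersurfaces with constant higher order mean curvatures}, Rev. Mat. Iberoamericana \textbf{3} (1987), 447--453.
\bibitem{R2} A. Ros, \emph{Compact hypersurfaces with constant scalar curvature and a congruence theorem}, J. Differential Geom. \textbf{27} (1988), 215--220.
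\bibitem{Tr} N.~S. Trudinger, \emph{On the Dirichlet problem for Hessian equations}, Acta Math. \textbf{175} (1995), 151--164.
\bibitem{WZ} Y. Wei and X. Zhang, \emph{Alexandrov--Fenchel inequalities for convex bodies in hyperbolic space}, arXiv:2611.41083.
\bibitem{We} H.~C. Wente, \emph{Counterexample to a conjecture of H. Hopf}, Pacific J. Math. \textbf{121} (1986), 193--243.
\bibitem{Y} S.-T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982, 669--706.
\end{thebibliography}

\end{document}
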